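\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}

\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BT}{\mathbb{T}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\Qellbar}{\overline{\mathbb{Q}}_\ell}
\newcommand{\pD}{{}^{p}D}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Fib}{Fib}
\let\leq\leqslant
\let\geq\geqslant

\begin{document}

\title[Equidistribution of Fermat quotients]{Nearby cycles and the equidistribution of \\ Fermat quotients over $\BF_q[T]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

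\begin{abstract}
Let $a$ be a fixed base. A conjecture of Katz, based on a heuristic of Crandall, Dilcher and Pomerance, predicts that the Fermat quotients of $a$, divided by the prime, become equidistributed as the prime varies. We prove the analog of this conjecture for $\BF_q[T]$, for every fixed odd $q>2^{480}$ and every base with non-zero derivative, with a power saving in the discrepancy. We also determine the distribution of Fibonacci quotients and of Wilson quotients; the latter equidistribute only in a proper subgroup.

These results are instances of an estimate for sums over primes $P$ whose phase is a rational function of the derivatives of $P$. The underlying sheaf on the space of squarefree polynomials is wildly ramified. We show that its nearby cycles at infinity factorize over clusters of roots in a range of degrees, and deduce that its cohomology vanishes in a linear range by restricting to a cone of perfect squares.
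\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\ssec{Overview}

\sssec{\textbf{Fermat quotients}}
Let $a\geq 2$ be an integer. The Fermat quotient of $a$ at a prime $p\nmid a$ is the class of $(a^{p-1}-1)/p$ modulo $p$, and $p$ is a Wieferich prime if this class is zero. Crandall, Dilcher and Pomerance \cite{CDP} model Fermat quotients and Wilson quotients as random residues. Katz \cite{K2} has made this into an equidistribution conjecture: for fixed $a$, the Fermat quotients divided by $p$ should be equidistributed in $\mathbb{R}/\mathbb{Z}$ as $p$ varies. To our knowledge no statement of this kind has been proved for any base over any global field.

\sssec{\textbf{The problem over $\BF_q[T]$}}
In this article we treat the polynomial ring over a fixed finite field $\BF_q$ of characteristic $p$. A \emph{prime} is a monic irreducible polynomial $P$, and $|P|=q^{\deg P}$. The role of the circle is played by the compact group $\BT=T^{-1}\BF_q[[T^{-1}]]$. A residue class $w$ modulo $P$ defines a point $w/P\in\BT$ via its representative of degree less than $\deg P$. For $a\in\BF_q[T]$ and $P\nmid a$ we set
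$$Q_P(a)\ =\ \frac{a^{|P|-1}-1}{P}\ \bmod P .$$
If $a'=0$ these classes all vanish. Otherwise the question is whether the points $Q_P(a)/P$, for $P$ of degree $n$, equidistribute in $\BT$ as $n\to\infty$.

\ssec{Main results about Fermat quotients}

We give here an informal account; the precise statements are collected in Section \ref{statements}.

\sssec{\textbf{Equidistribution}}
Theorem \ref{fermat} answers the question affirmatively for all odd $q>2^{480}$, prime or not, with a power saving. The saving allows us to count \emph{near-Wieferich primes}. For example, if $q>2^{960}$ and $m\leq n/25$, the number of primes of degree $n$ with $\deg Q_P(a)<n-m$ is asymptotic to $q^{n-m}/n$.

The assumption that $q$ is odd is necessary; see \ref{remarks}. The lower bound on $q$ comes from an estimate for Betti numbers which we have not optimized. Our method does not reach small odd $q$, and it says nothing about the integers.

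\sssec{\textbf{Fibonacci and Wilson quotients}}
The same equidistribution holds for the Fibonacci quotients, whose vanishing defines the analog of Wall--Sun--Sun primes. For Wilson quotients the random model is false: they equidistribute in the closed subgroup of those series $\sum c_iT^{-i}$ with $c_i=0$ for all $i\equiv 1\bmod p$ (Theorem \ref{wilson}).

\sssec{\textbf{Higher digits and general expressions}}
Up to the factor $-a$, the Fermat quotient is the coefficient of $P$ in the Teichm\"uller expansion of $a$. Theorem \ref{digits} shows that the coefficients of $P,\dots,P^r$ are jointly equidistributed once $q$ is large in terms of $r$.

All these quantities are \emph{differential expressions}: polynomials in $1/P'$ and in the quotients of the higher derivatives of $P$ by $P'$. Theorem \ref{weyl} bounds the Weyl sum of any differential expression satisfying a local condition at the collision of two roots. For expressions with polynomial coefficients this condition is also necessary, so that any tuple of them equidistributes in a closed subgroup for large $q$ (Theorem \ref{subgroup}).

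\ssec{Relation to earlier work}

\sssec{\textbf{Fermat quotients}}
Over the integers, equidistribution is known when the base varies: see Heath-Brown \cite{HB} for a fixed prime, and Shparlinski \cite{Sh} for shorter ranges of bases and almost all primes. Over $\BF_q[T]$, Thakur \cite{T1}, \cite{T2} has related the Fermat and Wilson congruences to derivatives. The formulas for $Q_P(a)$ and for the Wilson quotient in Lemma \ref{formulas} should be credited to that work. They decide when the quotients vanish, but not how they are distributed.

\sssec{\textbf{Sums over primes}}
The Weyl sums we have to bound are
$$\sum_{\deg P=n}\psi\Bigl(\sum_{P(x)=0}\frac{h(x)}{P'(x)^2}\Bigr),\qquad h\in\BF_q(T)^\times ,$$
where $\psi$ is an additive character. Equidistribution theorems over the places of a function field, such as those of \cite{FLLX}, usually concern the Frobenius classes of one sheaf on a curve. They do not apply here, since $P'(x)$ depends on all the conjugates of $x$. One has to work on the space of all polynomials of degree $n$.

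For tame sheaves on this space, such as those governing Gauss sums, one can use the homology of braid groups; see Ma \cite{Ma} and the references there. Our sheaf is wildly ramified along the discriminant, so we work in characteristic $p$ throughout. The use of vanishing cycles and of perversity at infinity for such sums is due to Sawin \cite{Sa} and Sawin--Shusterman \cite{SS}. We detect primes by exterior powers as in \cite{Sa}. Equations of low degree for squarefree polynomials, which we use to bound Betti numbers, appear for the same purpose in \cite{GWX}.

\ssec{Proofs via nearby cycles}

\sssec{\textbf{The degeneration}}
Write a monic polynomial as $F/s$, where $F$ has degree at most $n$ and $s$ is its coefficient of $T^n$. By the contraction principle, the cohomology we need is seen in a stalk at $F=0$. We study it via the nearby cycles of the function $s$.

\sssec{\textbf{Factorization in a range}}
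If the roots of $F$ fall into clusters, our sheaf is a tensor product over the clusters. In Schieder's work on the Drinfeld--Lafforgue--Vinberg degeneration \cite{Sch}, a contracting action is combined with local models which \emph{factorize in families}, that is, which are fiber products over the base $\BA^1$; the nearby cycles then factorize. We use this technique, but in our situation the product structure is only present when few roots collide. Perversity shows that the nearby cycles nevertheless factorize everywhere in low cohomological degrees.

\sssec{\textbf{Squares}}
Each double root of $F$ raises the lowest degree of the nearby cycles by one. The stalks at most perfect squares thus vanish in a long range. A local Lefschetz argument, in the manner of \cite[Exp.~XIV]{SGA2}, carries this vanishing from a cone of squares to its vertex.

\ssec{Structure of the article}
Section \ref{expressions} introduces differential expressions and the local condition on them. Section \ref{statements} recalls the facts on perverse sheaves that we use and states the theorems. Section \ref{models} constructs the degeneration and its local models, and Section \ref{nearby} bounds the stalks of the nearby cycles. The vanishing theorem is proved in Section \ref{vanishing} and applied to primes in Section \ref{application}.

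\ssec{Notation and conventions}
From now on $p$ is odd. We write $\sk$ for an algebraic closure of $\BF_q$ and $\pi(n)\sim q^n/n$ for the number of primes of degree $n$. The Hasse derivatives $f^{[i]}$ are defined by $f(T+\epsilon)=\sum f^{[i]}(T)\epsilon^i$.

Let $\psi(c)=\exp(2\pi i\operatorname{Tr}_{\BF_q/\BF_p}(c)/p)$. For a Laurent series $\alpha$ in $T^{-1}$ let $\res\alpha$ be its coefficient of $T^{-1}$, and let $e(\alpha)=\psi(\res\alpha)$. The characters of $\BT$ are the maps $\alpha\mapsto e(h\alpha)$ with $h\in\BF_q[T]$. For $f$ squarefree, partial fractions give
\begin{equation}\label{residue}
\res(w/f)\ =\ \sum_{f(x)=0}\frac{w(x)}{f'(x)} .
\end{equation}
Equidistribution always refers to the primes of degree $n$ as $n\to\infty$.

Sheaves have coefficients in $\Qellbar\cong\mathbb{C}$ with $\ell\neq p$, and functors are derived. We write $\CL(\Phi)$ for the rank one sheaf attached to $\psi$ and to the Artin--Schreier cover $z^p-z=\Phi$. Cohomology is taken over $\sk$, and in Sections \ref{models} to \ref{vanishing} all varieties are over $\sk$.

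\section{Differential expressions}
\label{expressions}

\ssec{The definition}

Fix integers $r\geq 2$ and $d\geq 1$ and a non-zero $b\in\BF_q[T]$. A \emph{differential expression of type $(r,d)$} with denominator $b$ is an element
$$R\ \in\ b^{-1}\,\BF_q[T,Z_1,\dots,Z_r]$$
of total degree at most $d$ in the $Z_i$. Its \emph{height} is the maximum of the degrees in $T$ of $b$ and of $bR$. Let $\Sigma\subset\BP^1$ consist of $\infty$ and the zeros of $b$.

For a squarefree polynomial $f$ prime to $b$, let $R(f)$ be the residue class modulo $f$ obtained by substituting
$$Z_1=1/f',\qquad Z_i=f^{[i]}/f'\quad(2\leq i\leq r).$$
For a rational function $f$ with a simple zero at $x\notin\Sigma$ we put
$$\phi(x;f)\ =\ \frac{1}{f'(x)}\,R\Bigl(x,\frac{1}{f'(x)},\frac{f^{[2]}(x)}{f'(x)},\dots,\frac{f^{[r]}(x)}{f'(x)}\Bigr).$$
This depends only on $f$ modulo $(T-x)^{r+1}$. By \eqref{residue} we have
$$e(R(f)/f)=\psi(\Phi(f)),\qquad\text{where}\quad \Phi(f)=\sum_{f(x)=0}\phi(x;f).$$

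\ssec{The arithmetic examples}

Let $a\in\BF_q[T]$ and let $P$ be a prime of degree $n$. Define $a_0=0$, $a_1=1$ and $a_{m+1}=aa_m+a_{m-1}$. If $P\nmid a^2+4$, let $\varepsilon=\pm1$ be the quadratic symbol of $a^2+4$ modulo $P$. Let $\Pi_n$ be the product of all non-zero polynomials of degree less than $n$. The \emph{Fibonacci quotient} and the \emph{Wilson quotient} are
$$\Fib_P(a)=\frac{a_{|P|-\varepsilon}}{P}\bmod P,\qquad W_P=\frac{\Pi_n+1}{P}\bmod P .$$
Finally, the \emph{digits} $\tau_{m,P}(a)\in\BF_q[T]/P$ are defined by the expansion $a=\sum_{m\geq0}[\tau_{m,P}(a)]P^m$ in the completion at $P$, where the brackets denote Teichm\"uller lifts.

\begin{lemma}\label{formulas}
These classes are the values at $P$ of differential expressions independent of $P$:
$$Q_P(a)=-\frac{a'}{a}Z_1,\qquad \Fib_P(a)=-\frac{2a'}{a^2+4}Z_1,\qquad W_P=Z_1Z_2,$$
and $\tau_{1,P}(a)=a'Z_1$. For $m\geq2$ we have
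$$\tau_{m,P}(a)=-a'Z_1^mZ_m+R_m ,$$
where $R_m\in\BF_q[T,Z_1,\dots,Z_{m-1}]$ has degree at most $2m-1$ in the $Z_i$.
\end{lemma}

\begin{proof}
Fix a root $x$ of $P$. If $P$ divides $g$, then $g/P\equiv g'/P'$ modulo $P$. The first formula follows at once.

For the second, let $\alpha,\beta\in\sk[[T-x]]$ be the roots of $X^2-aX-1$. Then $a_m=(\alpha^m-\beta^m)/(\alpha-\beta)$ and $\alpha'/\alpha=-\beta'/\beta=a'/(\alpha-\beta)$. For $m=|P|-\varepsilon$ we have $\alpha(x)^m=\beta(x)^m=\varepsilon$, and $m=-\varepsilon$ in $\BF_p$. Hence $a_m$ vanishes at $x$, with derivative $-2a'/(\alpha-\beta)^2=-2a'/(a^2+4)$.

For the third, note that $\Pi_n(x)=-1$. Let $\lambda_0,\dots,\lambda_{n-1}$ be the Lagrange basis for the nodes $x^{q^i}$. If $\deg g<n$, then $g'(x)=\sum_i\lambda_i'(x)\,g(x)^{q^i}$. Therefore
$$\frac{\Pi_n'(x)}{\Pi_n(x)}\ =\ \sum_{i=0}^{n-1}\lambda_i'(x)\sum_{z\in\BF_{q^n}^\times}z^{q^i-1}\ =\ -\lambda_0'(x)\ =\ -\frac{P^{[2]}(x)}{P'(x)} .$$

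For the digits, identify the completion with $\BF_{q^n}[[\epsilon]]$, where $\epsilon=T-x$. The Teichm\"uller lifts are the constants. Inverting the series $Z_1P=\epsilon+Z_2\epsilon^2+\cdots$ gives $\epsilon=\sum_{m\geq1}\rho_m\cdot(Z_1P)^m$. Here $\rho_1=1$, and for $m\geq2$ the sum $\rho_m+Z_m$ is a universal polynomial in $Z_2,\dots,Z_{m-1}$ of degree at most $m-1$. Now substitute into $a=\sum_i a^{[i]}(x)\epsilon^i$.
\end{proof}

\ssec{Ramified expressions}

\sssec{The collision of two roots}
Let $N$ be the smooth $\sk$-variety of triples $(x_1,x_2,u)$, where $x_1,x_2\notin\Sigma$ and $u$ is a polynomial of degree less than $2r$ with $u(x_1)u(x_2)\neq0$. Put $c=(T-x_1)(T-x_2)$. The function
$$\Phi_N\ =\ \phi(x_1;cu)+\phi(x_2;cu)$$
is regular away from the irreducible divisor $x_1=x_2$. We call $R$ \emph{ramified} if the cover $z^p-z=\Phi_N$ is ramified at the generic point of this divisor. The unramified expressions form a group under addition.

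\begin{lemma}\label{criterion}
Let $h\in\BF_q(T)^\times$. The following expressions are ramified:
\begin{itemize}
\item[(a)] $R=hZ_1$;
\item[(b)] $R=hZ_1^mZ_m+R'$, where $2\leq m\leq r$ and $R'$ involves only $T$ and $Z_1,\dots,Z_{m-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
A pole of order prime to $p$ forces ramification. In case (a) we have
$$\Phi_N=\frac{1}{(x_1-x_2)^2}\Bigl(\frac{h(x_1)}{u(x_1)^2}+\frac{h(x_2)}{u(x_2)^2}\Bigr),$$
which has a pole of order exactly $2$.

In case (b), let $\theta$ be the automorphism $u\mapsto u+c^{m-1}(T-x_2)$ of $N$. It preserves the divisor $x_1=x_2$ and adds $c^m(T-x_2)$ to $cu$. Among the Hasse derivatives of order at most $m$ at $x_1$ and $x_2$, only the $m$-th one at $x_1$ changes, namely by $(x_1-x_2)^{m+1}$. Hence
$$\theta^*\Phi_N-\Phi_N\ =\ \frac{h(x_1)}{(x_1-x_2)\,u(x_1)^{m+2}} .$$
If $\Phi_N$ defined an unramified cover, so would this difference. But the difference has a simple pole.
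\end{proof}

In the absence of denominators, ramification is necessary for cancellation:

\begin{lemma}\label{unramified}
Let $R$ be unramified, with $b=1$ and of height $H$. Then $e(R(f)/f)=1$ for every squarefree $f\in\BF_q[T]$ of degree $n\geq H+2$.
\end{lemma}

\begin{proof}
View $\Phi$ as a rational function on the projective completion $\BP^{n+1}$ of the space of polynomials of degree at most $n$. We check that $z^p-z=\Phi$ is unramified along the three divisors where $\Phi$ could have a pole.

A general point of the discriminant has one double root and no other multiple root. After ordering the two colliding roots, $\Phi$ is the sum of a regular function and a pullback of $\Phi_N$. So the cover becomes unramified after an extension of degree $2$, and is unramified since $p$ is odd.

Along the divisor where the coefficient $s$ of $T^n$ vanishes, one root $x$ has a simple pole. Write $f=s(T-x)f_1$, with $f_1$ monic and with regular coefficients. Then $f^{[i]}(x)=sf_1^{[i-1]}(x)$ has a pole of order at most $n-2$, with equality for $i=1$. Thus the $Z_i$ are regular, and $\phi(x;f)$ has valuation at least $n-2-H\geq0$. The other roots contribute regular terms.

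Finally, $\Phi(f/t)$ is a polynomial in $t$ without constant term. So $\Phi$ is regular and zero at those points of the hyperplane at infinity which come from squarefree polynomials of degree $n$.

By purity of the branch locus the cover extends to an \'etale cover of $\BP^{n+1}_{\BF_q}$. It is therefore constant. It splits over a rational point at infinity, so it is trivial.
\end{proof}

\section{Statement of main theorems}
\label{statements}

\ssec{Preliminaries about perverse sheaves and nearby cycles}

\sssec{Perverse sheaves}
We write $D^{\geq i}$ and $\pD^{\geq i}$ for the ordinary and the perverse t-structure. Pushforward along an affine open immersion preserves perversity \cite[4.1.3]{BBD}. External products commute with pushforward and preserve perversity \cite[4.2.7, 4.2.8]{BBD}.

\begin{lemma}\label{depth}
Let $X$ and $Y$ be smooth varieties of pure dimension.
\begin{itemize}
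\item[(a)] For any morphism $g:X\to Y$, the functor $g^*$ maps $\pD^{\geq\dim Y}$ to $\pD^{\geq\dim X}$.
\item[(b)] If $M_1[\dim Y],\dots,M_t[\dim Y]$ are perverse on $Y$, then $\bigotimes_i M_i$ lies in $\pD^{\geq\dim Y}$.
\item[(c)] An object of $\pD^{\geq i}$ with support of dimension at most $\delta$ lies in $D^{\geq i-\delta}$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), factor $g$ through its graph. Smooth pullback raises perverse degrees by the relative dimension \cite[4.2.4]{BBD}. The graph is locally cut out by $\dim Y$ equations, and restriction to a Cartier divisor lowers perverse degrees by at most one \cite[4.1.10]{BBD}. Part (b) is (a) for the diagonal of $Y^t$. Part (c) holds because a perverse sheaf with support of dimension at most $\delta$ lies in $D^{\geq-\delta}$.
\end{proof}

\sssec{Nearby cycles}\label{psifacts}
For a morphism $s:Y\to\BA^1$ with special fiber $Y_0$, we denote by $\Psi$ the full nearby cycles functor, without shift. Its stalk at $w\in Y_0$ is the cohomology of the Milnor fiber, that is, of the geometric generic fiber of the strict localization of $Y$ at $w$. We use the following properties.
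\begin{itemize}
\item[(i)] $\Psi$ commutes with smooth pullback, and with tensoring by a sheaf which is lisse on $Y$.
\item[(ii)] $\Psi$ takes perverse sheaves on the generic fiber to perverse sheaves on $Y_0$ \cite[4.5]{Il}.
\item[(iii)] (Gabber) On a fiber product over $\BA^1$, the natural map $\Psi M_1\boxtimes\Psi M_2\to\Psi(M_1\boxtimes M_2)$ is an isomorphism \cite[4.7]{Il}.
\item[(iv)] If $j$ is the inclusion of $\{s\neq0\}$, then $(j_*M)|_{Y_0}$ is obtained from $\Psi M$ by taking derived invariants under the inertia group.
\end{itemize}

\sssec{The contraction principle}\label{contraction}
If a complex $K$ on a vector space $V$ is equivariant for the scaling action of $\BG_m$, then $H^*(V,K)$ is the stalk of $K$ at the origin; see \cite[Sec.~3]{Br}.

\ssec{The vanishing theorem}

Let $U$ be the smooth $n$-dimensional variety of monic squarefree polynomials of degree $n$ prime to $b$. Let $\CR$ be the lisse sheaf of rank $n$ on $U$ whose stalk at $f$ has the roots of $f$ as a basis. We set
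$$\CE\ =\ \CL(\Phi)\otimes\bigoplus_{j=0}^n\Lambda^j\CR,\qquad\qquad \kappa\ =\ \Bigl\lfloor\frac{n}{2r+2}\Bigr\rfloor-1 .$$

\begin{theorem}\label{main}
If $R$ is ramified, then $H^i_c(U,\CE)=0$ for all $i>2n-\kappa$.
\end{theorem}

No assumption on the size of $q$ or on the height of $R$ is made here.

\ssec{Weyl sums over primes}

\begin{theorem}\label{weyl}
Let $R$ be a ramified expression of type $(r,d)$ and of height at most $n$. Then
$$\Bigl|\sum_{\deg P=n,\ P\nmid b}e\bigl(R(P)/P\bigr)\Bigr|\ \leq\ 3nq\,(d+3)^{(2d+18)n}\,q^{\,n-\frac{n}{4r+4}} .$$
\end{theorem}

This saves a power of $q^n$ as soon as $q$ exceeds
$$q_0(r,d)\ =\ (d+3)^{(2d+18)(4r+4)} .$$
In particular $q_0(2,1)=2^{480}$.

\ssec{Equidistribution}

In the next three theorems $a\in\BF_q[T]$ satisfies $a'\neq0$.

\begin{theorem}\label{fermat}
Let $n>\deg a$ and $0\leq m\leq n-\deg a$. Let $I\subset\BT$ be defined by prescribing the coefficients of $T^{-1},\dots,T^{-m}$. Then
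$$\Bigl|\,\#\bigl\{P:\ \deg P=n,\ Q_P(a)/P\in I\bigr\}-q^{-m}\pi(n)\Bigr|\ \leq\ 3nq\,2^{40n}\,q^{11n/12}.$$
In particular, if $q>2^{480}$ the points $Q_P(a)/P$ equidistribute in $\BT$.
\end{theorem}

\begin{theorem}\label{wilson}
Let $q>2^{480}$. The points $\Fib_P(a)/P$ equidistribute in $\BT$. The points $W_P/P$ equidistribute for the Haar measure of the subgroup
$$\Bigl\{\,\sum_{i\geq1}c_iT^{-i}\ :\ c_i=0\ \text{ whenever }\ i\equiv1\bmod p\,\Bigr\}.$$
\end{theorem}

\begin{theorem}\label{digits}
If $r\geq 2$ and $q>q_0(r,2r-1)$, then the points $\bigl(\tau_{m,P}(a)/P\bigr)_{1\leq m\leq r}$ equidistribute in $\BT^r$.
\end{theorem}

\begin{theorem}\label{subgroup}
Let $R_1,\dots,R_t$ be expressions of type $(r,d)$ with $b=1$, and let $q>q_0(r,d)$. Let $\Gamma\subset\BF_q[T]^t$ be the group of those $(h_i)$ for which $\sum h_iR_i$ is unramified. Then the points $(R_i(P)/P)_{1\leq i\leq t}$ equidistribute for the Haar measure of the annihilator of $\Gamma$ in $\BT^t$.
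\end{theorem}

\section{The degeneration and its local models}
\label{models}

\ssec{The degeneration}

Let $V$ be the vector space of polynomials $F$ of degree at most $n$. Let $s:V\to\BA^1$ be the coefficient of $T^n$, and let $V_0$ be its zero locus, of dimension $n$. A non-zero $F\in V$ defines a divisor of degree $n$ on $\BP^1$, which contains $\infty$ precisely when $s=0$. We refer to all its points as roots of $F$.

\sssec{Clusters}
Let $Y\to V\smallsetminus\{0\}$ be \'etale, and let $E\subset\BP^1\times Y$ be the universal divisor. A \emph{cluster} is an open and closed subscheme $C\subset E$. Let $Y(C)\subset Y$ be the locus where $s\neq0$ and where the fiber of $C$ is reduced and disjoint from $\Sigma$. It is the complement of a Cartier divisor.

Over $Y(C)$ the cluster is finite \'etale and consists of simple roots of $F$. We thus have a permutation sheaf $\CR_C$, and we define
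$$\Phi_C=\sum_{x\in C}\phi(x;F/s),\qquad \CE_C=\CL(\Phi_C)\otimes\bigoplus_j\Lambda^j\CR_C .$$
For $C=E$ this is the pullback of $\CE$ under $F\mapsto F/s$.

\sssec{Nearby cycles of clusters}
Let $\Psi_C$ denote the nearby cycles of the $*$-extension of $\CE_C$ to $Y$. Then $\Psi_C$ lies in $D^{\geq0}$, and $\Psi_C[n]$ is perverse on $Y_0$ by \ref{psifacts}(ii).

If $C$ is the disjoint union of clusters $C_i$, then $Y(C)=\bigcap Y(C_i)$, and on this locus $\CE_C=\bigotimes\CE_{C_i}$. Cup product therefore gives a map
\begin{equation}\label{cup}
\bigotimes_i\Psi_{C_i}\ \longrightarrow\ \Psi_C .
\end{equation}
These maps are compatible with refining the decomposition and with \'etale localization.

\ssec{Factorization in families}

Let $w\in Y_0(\sk)$ have divisor $\sum m_x\,x$. After passing to an \'etale neighborhood of $w$, the divisor $E$ is the disjoint union of clusters $E_x$ of degree $m_x$. Call a root $x$ \emph{ordinary} if $m_x=1$ and $x\notin\Sigma$, and \emph{special} otherwise. The point $\infty$ is always a special root. Let $m(w)$ be the sum of the multiplicities of the special roots.

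\begin{lemma}\label{ordinary}
If $x$ is ordinary, then $\CE_{E_x}$ extends to a lisse sheaf on a neighborhood of $w$ in $Y$.
\end{lemma}

\begin{proof}
Near $w$ the root is a regular function $x$, and $F'(x)$ and $b(x)$ are units. Hence
$$\phi(x;F/s)=\frac{s}{F'(x)}\,R\Bigl(x,\frac{s}{F'(x)},\frac{F^{[2]}(x)}{F'(x)},\dots,\frac{F^{[r]}(x)}{F'(x)}\Bigr)$$
is regular, also along $s=0$.
\end{proof}

\begin{proposition}\label{localmodels}
Assume that $(r+1)\,m(w)\leq n$. After shrinking $Y$, there are smooth morphisms $N_x\to\BA^1$ and maps $Y\to N_x$ over $\BA^1$, indexed by the special roots, with the following properties.
\begin{itemize}
\item[(a)] The open set $Y(E_x)$ and the sheaf $\CE_{E_x}$ are pulled back from $N_x$.
\item[(b)] The map from $Y$ to the fiber product of the $N_x$ over $\BA^1$ is smooth.
\end{itemize}
\end{proposition}

\begin{proof}
Write $m=m(w)$. Choose $T_0\in\sk$ which is not a root at $w$, and put $y=1/(T-T_0)$. Then $F=y^{-n}\widehat F(y)$, where $\widehat F$ is a polynomial of degree $n$ and $s=\widehat F(0)$. Factor
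$$\widehat F\ =\ u\prod_{x\ \text{special}}c_x ,$$
where $c_x$ is the monic polynomial in $y$ defining $E_x$. The factors are pairwise coprime. So the $c_x$, together with the polynomial $u$ of degree at most $n-m$, form \'etale coordinates on $Y$.

Put $\gamma_x=c_x^r$ for $x\neq\infty$ and $\gamma_\infty=y\,c_\infty^r$. Let $v_x$ be the remainder of $\widehat F/c_x$ modulo $\gamma_x$. Let $M_x$ be the space of pairs $(c,v)$ with $c$ monic of degree $m_x$ and $\deg v<\deg\gamma_x$, such that $v$ is prime to $c$, and such that $v(0)\neq0$ if $x=\infty$. Near $w$ we obtain a map
$$Y\ \longrightarrow\ \prod_xM_x,\qquad F\longmapsto(c_x,v_x)_x .$$
For fixed $c_x$ it is linear in $u$. The $\gamma_x$ are pairwise coprime, of total degree $rm+1\leq n-m+1$. By the Chinese remainder theorem this linear map is surjective. Hence the displayed map is smooth.

Let $N_x=M_x\times\BA^1$ for $x\neq\infty$. Let $N_\infty=M_\infty$, with the smooth map $(c,v)\mapsto c(0)v(0)$ to $\BA^1$. Since $s=c_\infty(0)v_\infty(0)$, we obtain maps $Y\to N_x$ over $\BA^1$. The fiber product of the $N_x$ is $\prod M_x$, which proves (b).

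The cluster $E_x$ is determined by $c_x$. At each of its roots other than $\infty$, the function $y^{-n}c_xv_x$ has the same $r$-jet as $F$. So $\Phi_{E_x}$ can be computed from $(c_x,v_x,s)$ by the formula which defines it. This proves (a).
\end{proof}

\section{Nearby cycles}
\label{nearby}

In this section and the next we assume $\kappa\geq1$, since Theorem \ref{main} is otherwise trivial. In particular $n\geq4r+4$.

\ssec{Factorization in low degrees}

\begin{proposition}\label{factorization}
For any decomposition of $E$ into clusters $C_i$, the cone of the map $\bigotimes_i\Psi_{C_i}\to\Psi_E$ lies in $D^{\geq\kappa}$.
\end{proposition}

\begin{proof}
We first show that the map is an isomorphism at each point $w$ with $(r+1)m(w)\leq n$. Locally each $C_i$ is a union of clusters $E_x$. It therefore suffices to prove that \eqref{cup} is an isomorphism at $w$ for every subfamily of the $E_x$. By Lemma \ref{ordinary} and \ref{psifacts}(i) we may discard the ordinary roots.

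By Proposition \ref{localmodels}, the map from $Y$ to the fiber product of the $N_x$ in the remaining subfamily is smooth. By smooth base change, \eqref{cup} is the pullback of the corresponding map on this fiber product. There the $*$-extension of the external product is the external product of the $*$-extensions on the generic fiber, and the map is an isomorphism by \ref{psifacts}(iii).

Next we bound the dimension of the remaining locus. A polynomial whose special roots have total multiplicity $m$ has at most $(n-m)+m/2$ distinct roots outside the finite set $\Sigma$. Such polynomials thus form a constructible set of dimension at most $n+1-m/2$. If $(r+1)m>n$, then $m>2(\kappa+1)$. Hence the support of the cone has dimension at most $n-\kappa-1$.

Both $\Psi_E$ and $\bigotimes_i\Psi_{C_i}$ lie in $\pD^{\geq n}$, the latter by Lemma \ref{depth}(b). So the cone lies in $\pD^{\geq n-1}$. By Lemma \ref{depth}(c) it lies in $D^{\geq\kappa}$.
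\end{proof}

\ssec{The contribution of a double root}

\begin{lemma}\label{double}
Let $R$ be ramified, and let $x\notin\Sigma$ be a root of multiplicity exactly $2$ at $w\in Y_0(\sk)$. Then the stalk of $\Psi_{E_x}$ at $w$ lies in $D^{\geq1}$.
\end{lemma}

\begin{proof}
Let $\widetilde Y\to Y$ be the double cover which orders the two roots $x_1,x_2$ of the cluster. Write $F=cu$ with $c=(T-x_1)(T-x_2)$. Then $x_1$, $x_2$ and the coefficients of $u$ are \'etale coordinates near the point of $\widetilde Y$ above $w$, and $s$ is the coefficient of $T^{n-2}$ in $u$. Let $X$ be the Milnor fiber of $s$ at this point.

Since $s$ is smooth, $X$ is connected and normal. Since $s$ is also smooth on the divisor $x_1=x_2$, this divisor meets $X$. Its complement $X^\circ$ in $X$ is connected.

On $X^\circ$ the sheaf $\CE_{E_x}$ is a direct sum of copies of $\CL(\Phi_{E_x})$. A non-zero class in degree $0$ of the stalk would give a non-zero section of this rank one sheaf over $X^\circ$. The cover $z^p-z=\Phi_{E_x}$ would then split over $X^\circ$, and in particular be unramified along $x_1=x_2$ in $X$.

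Let $\bar\eta$ be the geometric generic point of $\BA^1$, and consider the map
$$\widetilde Y_{\bar\eta}\ \longrightarrow\ N_{\bar\eta},\qquad (x_1,x_2,u)\longmapsto(x_1,\ x_2,\ u/s\bmod c^r).$$
It is smooth because $n-2\geq2r$, and it pulls $\Phi_N$ back to $\Phi_{E_x}$. The scheme $X$ is pro-\'etale over $\widetilde Y_{\bar\eta}$. Ramification along a divisor is preserved by such pullbacks and by extension of the algebraically closed base field. So the cover is ramified along $x_1=x_2$ in $X$, a contradiction.
\end{proof}

\ssec{Polynomials with many double roots}

Let $V^\circ\subset V$ be the open set where $s\neq0$ and $F/s\in U$. Thus $V^\circ\cong U\times\BG_m$. Let $K$ be the $*$-extension to $V$ of the pullback of $\CE$ to $V^\circ$. Since $V^\circ$ is affine, $K[n+1]$ is perverse.

\begin{proposition}\label{stalks}
Let $R$ be ramified. Suppose that the non-zero polynomial $F\in V_0$ has at least $\kappa$ roots outside $\Sigma$ of multiplicity exactly $2$. Then the stalk of $K$ at $F$ lies in $D^{\geq\kappa}$.
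\end{proposition}

\begin{proof}
On an \'etale neighborhood of $F$, decompose $E$ into the clusters $E_x$. All the $\Psi_{E_x}$ lie in $D^{\geq0}$, and by Lemma \ref{double} at least $\kappa$ of them have stalk in $D^{\geq1}$. The stalk of their tensor product thus lies in $D^{\geq\kappa}$. By Proposition \ref{factorization} so does the stalk of $\Psi_E$. We conclude by \ref{psifacts}(iv).
\end{proof}

\section{Proof of the vanishing theorem}
\label{vanishing}

\ssec{A cone of squares}

Let $g=\lfloor(n-1)/2\rfloor$. If $G$ has degree at most $g$, then $G^2$ lies in $V_0$.

\begin{lemma}\label{subspace}
There is a $\kappa$-dimensional vector space $L$ of polynomials of degree at most $g$ such that every non-zero $G\in L$ has at least $\kappa$ simple roots outside $\Sigma$.
\end{lemma}

\begin{proof}
A non-zero polynomial of degree at most $g$ with fewer than $\kappa$ simple roots outside $\Sigma$ has at most $(g+\kappa-1)/2$ distinct roots outside $\Sigma$. Such polynomials therefore lie in a closed subset of $\BP^g$ of dimension at most $(g+\kappa-1)/2$. Since $r\geq2$ we have $3\kappa\leq n/2\leq g+1$, so this dimension is at most $g-\kappa$. A general linear subspace of $\BP^g$ of dimension $\kappa-1$ avoids this subset.
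\end{proof}

\ssec{Proof of Theorem \ref{main}}

Let $M$ be the pullback of $K$ along the map $L\to V$, $G\mapsto G^2$. Let $i$ and $j$ denote the inclusions into $L$ of the origin and of its complement.

By Lemma \ref{depth}(a) we have $M\in\pD^{\geq\kappa}$, and hence $i^!M\in D^{\geq\kappa}$. By Lemma \ref{subspace} and Proposition \ref{stalks} we have $j^*M\in D^{\geq\kappa}$. The triangle
$$i_*i^!M\ \longrightarrow\ M\ \longrightarrow\ j_*j^*M\ \stackrel{+1}{\longrightarrow}$$
now shows that $M\in D^{\geq\kappa}$. In particular the stalk of $K$ at the origin of $V$ lies in $D^{\geq\kappa}$.

The complex $K$ is equivariant under scaling. By \ref{contraction} its stalk at the origin is
$$H^*(V^\circ,K)\ =\ H^*(U,\CE)\otimes H^*(\BG_m,\Qellbar).$$
Hence $H^*(U,\CE)$ vanishes in degrees less than $\kappa$.

The dual of $\CE$ is the sheaf attached to $-R$, which is also ramified. So the same vanishing holds for the dual, and Poincar\'e duality on $U$ gives the theorem. \qed

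\section{Application to sums over primes}
\label{application}

\ssec{Proof of Theorem \ref{weyl}}

\sssec{Detecting primes}
For $\nu\geq1$ let $\psi_\nu$ be the composite of $\psi$ with the trace from $\BF_{q^\nu}$ to $\BF_q$. For $1\leq j\leq n$ put
$$S_j(\nu)\ =\ \sum_{f\in U(\BF_{q^\nu})}\psi_\nu(\Phi(f))\sum_{A\mid f,\ \deg A=j}\mu(A),$$
where $A$ is monic and $\mu$ is the M\"obius function of $\BF_{q^\nu}[T]$. For squarefree $f$ we have
$$\sum_{A\mid f}\mu(A)X^{\deg A}\ =\ \prod_{P\mid f}(1-X^{\deg P})\ =\ \det(1-X\operatorname{Frob}\mid\CR_f).$$
The derivative at $X=1$ equals $-n$ if $f$ is prime, and $0$ otherwise. Hence
\begin{equation}\label{sieve}
n\sum_{\deg P=n,\ P\nmid b}e(R(P)/P)\ =\ -\sum_{j=1}^nj\,S_j(1).
\end{equation}

The same identity shows that $(-1)^jS_j(\nu)$ is the sum of the Frobenius traces of $\CL(\Phi)\otimes\Lambda^j\CR$. This sheaf is pure of weight $0$, so by Deligne \cite[3.3.1]{De} its $H^i_c$ has weights at most $i$. The trace formula and Theorem \ref{main} give
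\begin{equation}\label{eigen}
S_j(\nu)\ =\ \sum_\alpha n_\alpha\,\alpha^\nu,\qquad |\alpha|\leq q^{\,n-\kappa/2},
\end{equation}
with distinct non-zero numbers $\alpha$ and integers $n_\alpha$, all independent of $\nu$.

\sssec{Counting the eigenvalues}
We use the following bound of Katz \cite[Theorem~12]{K1}. Let $X\subset\BA^{M_1}$ be defined by $M_2$ equations of degree at most $\delta$, and let $\lambda$ be a polynomial of degree at most $\delta$. Then
$$\dim H^*_c(X,\CL(\lambda))\ \leq\ 3(\delta+2)^{M_1+M_2}.$$

To apply it we rewrite $S_j(\nu)$. For $A$ monic of degree $j$, the Ramanujan sum formula reads $\mu(A)=\sum_\xi\psi_\nu(\xi_{j-1})$. Here $\xi$ runs over the polynomials of degree less than $j$ prime to $A$, and $\xi_{j-1}$ is the coefficient of $T^{j-1}$.

Let $\widetilde R(f)$ be the polynomial obtained from $b\,(f')^dR$ by substituting for the $Z_i$. Its coefficients have degree at most $d$ in those of $f$. Let $X_j$ be the variety defined by
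\begin{align*}
f&=AB, & \xi\xi^*&=1+At,\\
bf'u+fv&=1, & b\,(f')^dw&=\widetilde R(f)+fz .
\end{align*}
The unknowns are monic polynomials $f,A,B$ of degrees $n$, $j$, $n-j$; polynomials $\xi,\xi^*,t$ of degree less than $j$; polynomials $u,w$ of degree less than $n$; and polynomials $v,z$ of degree less than $2n$ and $(d+1)n$ respectively.

The equation $bf'u+fv=1$ says that $f\in U$. Given $f\in U$, a divisor $A$ and a unit $\xi$ modulo $A$, the other unknowns exist and are unique, because the height is at most $n$. Moreover $w$ represents $R(f)$, so $w_{n-1}=\Phi(f)$. Therefore
$$S_j(\nu)\ =\ \sum_{X_j(\BF_{q^\nu})}\psi_\nu(w_{n-1}+\xi_{j-1}).$$

There are at most $(d+10)n$ scalar unknowns. Comparing coefficients gives at most $n+2n+3n+(d+2)n=(d+8)n$ equations, of degree at most $d+1$. The functions $\nu\mapsto\alpha^\nu$ are linearly independent, so the trace formula for $X_j$ must yield the same expression \eqref{eigen} after cancellation. By Katz's bound,
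$$\sum_\alpha|n_\alpha|\ \leq\ 3(d+3)^{(2d+18)n}.$$

Thus $|S_j(1)|\leq3(d+3)^{(2d+18)n}q^{\,n-\kappa/2}$. Since $\kappa>\frac{n}{2r+2}-2$ and $\sum_jj\leq n^2$, the theorem follows from \eqref{sieve}. \qed

\ssec{Proof of the equidistribution theorems}

\begin{proof}[Proof of Theorem \ref{fermat}]
Fix $\alpha_0\in I$. The indicator function of $I$ is
$$\alpha\ \longmapsto\ q^{-m}\sum_{\deg h<m}e(h(\alpha-\alpha_0)).$$
The term $h=0$ contributes $q^{-m}\pi(n)$. For $h\neq0$, Lemma \ref{formulas} identifies $hQ_P(a)$ with the value of $R=-(ha'/a)Z_1$. This expression has type $(2,1)$ and height at most $n$, and it is ramified by Lemma \ref{criterion}(a). No prime of degree $n$ divides $a$. Now apply Theorem \ref{weyl}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wilson}]
The statement on Fibonacci quotients follows in the same way from Weyl's criterion.

For the Wilson quotient, fix $h\in\BF_q[T]$ and assume $\deg h\leq2n-2$. Then the residues of $h\,dT/P^2$ at the roots of $P$ sum to zero, that is,
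$$\sum_{P(x)=0}\Bigl(\frac{h'(x)}{P'(x)^2}-\frac{2h(x)P^{[2]}(x)}{P'(x)^3}\Bigr)\ =\ 0 .$$
By \eqref{residue} and Lemma \ref{formulas} this means that $e(hW_P/P)=e(R(P)/P)$ for $R=\tfrac12h'Z_1$. The average over $P$ is thus equal to $1$ if $h'=0$, and tends to $0$ otherwise by Theorem \ref{weyl}. The polynomials with $h'=0$ form the annihilator of the subgroup in the statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{digits}]
Let $(h_1,\dots,h_r)\in\BF_q[T]^r$ be non-zero, and let $m$ be the largest index with $h_m\neq0$. By Lemma \ref{formulas}, the class $\sum_ih_i\tau_{i,P}(a)$ is the value of an expression of type $(r,2r-1)$. It has the form of Lemma \ref{criterion}(a) if $m=1$, and of Lemma \ref{criterion}(b) if $m\geq2$. Theorem \ref{weyl} and Weyl's criterion give the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{subgroup}]
Consider the average over $P$ of the character of $\BT^t$ attached to $(h_i)$. If $(h_i)\in\Gamma$, it equals $1$ for large $n$ by Lemma \ref{unramified}. Otherwise it tends to $0$ by Theorem \ref{weyl}. These limits are the Fourier coefficients of the Haar measure of the annihilator of $\Gamma$.
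\end{proof}

\sssec{Remarks}\label{remarks}
The argument for Theorem \ref{fermat} also gives the joint law for several non-zero bases $a^{(1)},\dots,a^{(t)}$ when $q>2^{480}$. It is the Haar measure of the annihilator of those $(h_i)$ with $\sum_i h_i\,(a^{(i)})'/a^{(i)}=0$. In particular the Fermat quotients of two bases with non-zero derivative are never independent.

In characteristic $2$ equidistribution fails. There $a'=\gamma^2$ for a polynomial $\gamma$, and \eqref{residue} gives
$$\res\bigl(a\,Q_P(a)/P\bigr)\ =\ \sum_{P(x)=0}\frac{\gamma(x)^2}{P'(x)^2}\ =\ \bigl(\res(\gamma/P)\bigr)^2\ =\ 0$$
for all primes $P$ of large degree.

\end{document}
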